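# Strong Approximation for Ranks: Combinatorial Sums, Permutation Processes, and Empirical Copulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple statistics of random permutations and of multivariate ranks with their Gaussian limits. For Hoeffding's combinatorial sum with summands in the unit ball of a Hilbert space, a single coupling has logarithmic error in every direction, whatever the dimension and the covariance. For the empirical copula process in dimension $d$, we obtain the sup norm rate $n^{-1/2}(\log n)^{d+2}$ over a class that contains all nonsingular Gaussian copulas. The exponent $1/2$ is optimal. Earlier approximations of this process pass through Stute's representation, which limits them to $n^{-1/4}$.

## 1 Introduction

### 1.1 Motivation

Permutation tests and randomized experiments lead to sums $\sum_i f(i,\pi_i)$, where $\pi$ is a uniform permutation and $f$ ranges over a family of arrays. Rank methods for multivariate data lead to the empirical copula. In both settings, simultaneous inference replaces a discrete process by a Gaussian one. A strong approximation measures the cost of this replacement by placing both processes on one probability space.

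For the empirical distribution function on the line, the cost is $n^{-1/2}\log n$ [KMT75]. We ask whether rank processes in several variables admit the same power of $n$. There are two obstacles. Dyadic constructions lose a power of $n$ in dimensions above two. In addition, ranking evaluates the empirical process at random quantiles, and the usual linearization of this step leaves a remainder of order $n^{-1/4}$.

We address the first obstacle by writing each array as an inner product $f(i,j)=\langle\theta_f,v_{ij}\rangle$ and coupling the single vector $\sum_i v_{i\pi_i}$. We transport its law to the Gaussian law along a velocity field that is small in every direction. We address the second by constructing a new Gaussian process after each coordinate is ranked.

### 1.2 Contribution

For permutations, we prove a coupling inequality for Hilbert space valued combinatorial sums (Theorem 6.1). It requires only bounded summands. It gives a polylogarithmic approximation of permutation processes indexed by orthants, with arbitrary bounded weights and arbitrary marks (Corollary 6.1).

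For ranks, we determine the optimal power of $n$ in the strong approximation of the empirical copula process, in every dimension (Theorem 6.2). The coordinates may be dependent and the copula density may be unbounded.

Technically, the main ingredients are an estimate for a velocity field built from a Lyapunov equation (Lemmas B.1 and B.2), and a coupling for a Gaussian bridge under its own quantile time change (Proposition 5.1). Our couplings are constructed for each fixed $n$. We do not claim that the powers of $\log n$ are optimal.

## 2 Related work

The combinatorial central limit theorem is due to [Hoe51]. Rates are known for scalar sums [Bol84], in fixed dimension [BG93], and for smooth functionals of a partial sum process [BJ09]. [FK23] give Wasserstein bounds for the scalar sum, and [Cha12] uses Stein's method for strong embeddings of one dimensional walks. We control all directions of a vector valued sum with one coupling and no dependence on dimension.

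For independent observations, [Tus77] obtains the rate $n^{-1/2}\log^2 n$ for the uniform law on the square. In dimension $d$, [Mas89, Rio94, CY25] lead to $n^{-1/(2d)}$ for distribution functions, up to logarithms. [EMZ20] couple bounded independent vectors in Euclidean norm, with a factor equal to the square root of the dimension.

Weak convergence of the empirical copula process goes back to [Rüs76]. Its linearization with remainder $n^{-1/4}$, up to logarithms, is developed in [Stu84, Tsu05, Seg12]. Under independence, [DPY06] give a bivariate Gaussian approximation at that rate, and [Deh09] gives the exact order of the remainder. For regular copulas in dimension $d$, the best rate we know of combines the linearization with the couplings above and is $n^{-1/(2d)}$. Two independent coordinates form a special case close to [Tus77], for which we claim no priority.

Several of our techniques are borrowed. Bounding a transport cost by a velocity along a Gaussian interpolation follows [OV00], and its combination with exchangeable pairs and Hermite expansions follows [Bon20, FK23]. The Lyapunov equation describes infinitesimal optimal transport between Gaussian laws [BJL19]. The passage from a Poincaré inequality to moments follows [AS94]. The dyadic factorization of orthants is standard in discrepancy theory [MNT20].

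## 3 Rank processes

Let $\pi$ be a uniform permutation of $\{1,\dots,n\}$, $n\ge2$, with matrix $P_{ij}=1(\pi_i=j)$. Let $G$ be a Gaussian matrix with the same mean and covariance:
$$EG_{ij}=\frac1n,\qquad \operatorname{cov}(G_{ij},G_{kl})=\frac{(\delta_{ik}-1/n)(\delta_{jl}-1/n)}{n-1}.$$

**Definition 3.1 (Combinatorial sum).** For vectors $v_{ij}$ in a real Hilbert space, put
$$W=\sum_{i,j}(P_{ij}-1/n)v_{ij},\qquad W^G=\sum_{i,j}(G_{ij}-1/n)v_{ij}.$$
Their common covariance is $\Sigma$.

Next let $X_1,\dots,X_n$ be independent observations from a copula $C$ on $[0,1]^d$, $d\geq2$. Let $R_{il}$ be the rank of $X_{il}$ within coordinate $l$. Since ranks are invariant under increasing transformations, this covers all continuous marginals.

**Definition 3.2 (Empirical copula).**

1. The empirical copula is $C_n(u)=n^{-1}\#\{i:R_{il}\le nu_l\text{ for all }l\}$.
2. A *$C$-bridge* is a continuous centered Gaussian process $B$ with covariance $n\{C(u\wedge u')-C(u)C(u')\}$. Its margin $B_l(t)$ is its value at $u_l=t$ with all other coordinates equal to one.
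3. The limit process is $\mathbb G(u)=n^{-1/2}\{B(u)-\sum_l C_l(u)B_l(u_l)\}$, where $C_l=\partial C/\partial u_l$. We set $C_l(u)=0$ if $u_l\in\{0,1\}$.

Write $w(s)=s(1-s)$.

**Assumption 3.1 (Copula regularity).** For each $j$, the other coordinates have a conditional density $c_{j,s}$ given that coordinate $j$ equals $s\in(0,1)$. There is a constant $K$ such that:

1. $\|c_{j,s}^{1/2}-c_{j,t}^{1/2}\|_{L^2}\le K\int_s^t dr/w(r)$ whenever $s<t$;
2. each univariate margin of $c_{j,s}$ has density at most $K\{w(s)w(t)\}^{-1/2}$ at $t$.

Under this assumption $C_j(u)=\int_{z\le u_{-j}}c_{j,u_j}(z)\,dz$. Supplement D verifies the assumption for nonsingular Gaussian copulas and for all positive Lipschitz densities on the closed cube.

Throughout, $|\cdot|$ is the Euclidean or Hilbert–Schmidt norm, $\|Y\|_p=(E|Y|^p)^{1/p}$, and $L=\log n$. *With high probability* means with probability at least $1-n^{-\kappa}$ for all large $n$, where $\kappa>0$ is arbitrary and fixed. Constants in $\lesssim$ are absolute in Theorem 6.1 and its proof. Elsewhere they, and the threshold for $n$, may depend on $(d,K,\kappa)$. We enlarge the probability space whenever we join two couplings along a common marginal.

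## 4 Coupling

### 4.1 Exchangeable pair background

We work in the span of the $v_{ij}$, which is finite dimensional, and rescale so that $|v_{ij}|\le1/4$. Let $a_{ij}$ be obtained from $v_{ij}$ by centering rows and columns. Then
$$|a_{ij}|\le1,\qquad W=\sum_ia_{i\pi_i},\qquad \Sigma=\frac1{n-1}\sum_{i,j}a_{ij}a_{ij}^\top.$$

Exchanging $\pi_i$ and $\pi_j$ changes $W$ by
$$D_{ij}=a_{i\pi_j}+a_{j\pi_i}-a_{i\pi_i}-a_{j\pi_j}.$$
The same formula holds with $v$ in place of $a$, so $|D_{ij}|\le1$. For a function $\Phi$, write $\mathcal A\Phi(D)=n^{-1}\sum_{i<j}\Phi(D_{ij})$. We have
$$\mathcal AD=-W,\qquad E\mathcal A\Phi(W,D)=E\mathcal A\Phi(W+D,-D),\qquad E\mathcal A(DD^\top)=2\Sigma. \tag{1}$$
The first identity uses $\sum_{i\ne j}a_{i\pi_j}=-W$. The second holds because a transposition preserves the uniform law. The third follows from the first two with $\Phi(W,D)=DW^\top$.

### 4.2 Velocity representation

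Fix $p\ge2$, and let $\xi$ be a standard Gaussian vector independent of $\pi$. For $s\in[0,1]$, set
$$\alpha=(1-s)^{1/2},\qquad S=s\Sigma+pI,\qquad Z=S^{1/2}\xi,\qquad U_s=\alpha W+Z.$$
The laws of $U_0$ and $U_1$ are those of $W$ and $W^G$ with independent $N(0,pI)$ noise added. Define
$$A_D=\int_0^\infty e^{-tS}DD^\top e^{-tS}dt,\qquad h_D=S^{-1/2}D,\qquad \mathcal E(h)=e^{\langle h,\xi\rangle-|h|^2/2}.$$
The symmetric matrix $A_D$ solves the Lyapunov equation $SA_D+A_DS=DD^\top$.

**Proposition 4.1 (Velocity).** For $0<s<1$ and every smooth compactly supported $f$,
$$\frac d{ds}Ef(U_s)=E\langle V_s,\nabla f(U_s)\rangle,$$
where
$$2V_s=(E\mathcal AA_D)Z-\int_0^1\mathcal A\big\{\mathcal E(u\alpha h_D)\,A_D(Z-u\alpha D)\big\}\,du.$$

See Supplement A for the proof. Many velocities generate the same curve of laws. This one is useful because each of its linear functionals can be bounded without reference to the dimension.

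### 4.3 Construction

We use the superposition principle [AGS08, Theorem 8.2.1]. Suppose a weakly continuous curve of laws $\mu_s$ on a Euclidean space solves the continuity equation with a Borel field $\bar v_s$, and $\int_0^1\int|\bar v_s|^2d\mu_s\,ds<\infty$. Then there is a random absolutely continuous path with marginals $\mu_s$ that solves $\dot x_s=\bar v_s(x_s)$ for almost every $s$.

We take $\mu_s$ to be the law of $U_s$ and $\bar v_s(x)=E(V_s\mid U_s=x)$. The integrability condition is verified in Supplement B.

**Algorithm 4.1 (Coupling of $P$ and $G$).** Let $g$ and $g'$ denote standard Gaussian vectors, with $g$ independent of $P$ and $g'$ independent of $G$.

1. Draw the path $(\hat U_s)$ given by the superposition principle.
2. Draw $(P,g)$ from its conditional law given $W+p^{1/2}g=\hat U_0$.
3. Draw $(G,g')$ from its conditional law given $W^G+p^{1/2}g'=\hat U_1$.

By the inequalities of Minkowski and Jensen, every unit vector $\theta$ satisfies
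$$\|\langle\theta,W-W^G\rangle\|_p\le2p+\int_0^1\|\langle\theta,V_s\rangle\|_p\,ds. \tag{2}$$

## 5 Comparison to Stute's representation

Suppose the unranked counts have been approximated by $nC+B$. Ranking coordinate $j$ moves its argument by about $n^{-1/2}$, and $B$ changes by about $n^{1/4}$ over this distance. Stute's representation treats that change as a remainder. After division by $n^{1/2}$, the remainder is of order $n^{-1/4}$.

The displaced process is far from $B$, but it is close to a different $C$-bridge. A similar effect occurs for the quantile process on the line [CR78].

Let $t_k=k/n$, and call $\{t_0,\dots,t_n\}^d$ the grid. Fix $j$ and write $u=(t,y)$ with $t=u_j$. Define
$$\tau_k=\min\{t_i:nt_i+B_j(t_i)\ge k\}\quad(0\le k<n),\qquad\tau_n=1.$$

**Proposition 5.1 (Quantile time change).** Suppose Assumption 3.1 holds and $B$ is a $C$-bridge. There is a $C$-bridge $B'$ with $B'_j=B_j$ on the grid such that, with high probability,
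$$\big|(nC+B)(\tau_k,y)-(nC+B')(t_k,y)+C_j(t_k,y)B_j(t_k)\big|\lesssim L^{7/2}$$
at all grid points $(t_k,y)$.

See Supplement C for the proof. Applying the proposition once for each coordinate produces the $d$ correction terms in $\mathbb G$.

## 6 Uniform approximation

### 6.1 Feature map background

Let $\ell=\lceil\log_2m\rceil+1$. For $z\in\{1,\dots,m\}^d$, let $\phi(z)$ list the indicators that $z$ belongs to each product of dyadic intervals. Exactly $\ell^d$ of them equal one. Each lower orthant is a disjoint union of at most $\ell^d$ such boxes. Hence there are vectors $\theta_x$ with
$$1(z\le x)=\langle\theta_x,\phi(z)\rangle,\qquad|\phi(z)|=\ell^{d/2},\qquad|\theta_x|\le\ell^{d/2}. \tag{3}$$
A moment bound in each direction therefore gives a uniform bound over orthants.

### 6.2 Finite sample rates

**Theorem 6.1 (Combinatorial sums).** Suppose $|v_{ij}|\le1$, and let $p\ge2$. There is a coupling of $P$ and $G$ such that, for every $\theta$,
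$$\Big\|\sum_{i,j}(P_{ij}-G_{ij})\langle\theta,v_{ij}\rangle\Big\|_p\lesssim p\big\{p^{1/2}+\log(2+\|\Sigma\|_{op})\big\}|\theta|.$$

Double centering is an orthogonal projection of arrays, so
$$\|\Sigma\|_{op}\le\frac1{n-1}\sum_{i,j}|v_{ij}|^2\le2n. \tag{4}$$
Thus the error is logarithmic in $n$, while the sum itself may be of order $n^{1/2}$.

**Corollary 6.1 (Permutation processes).** For any weights $y_{ij}\in[-1,1]$ and marks $x_{ij}\in\mathbb R^d$, there is a coupling such that, with high probability,
$$\sup_{x\in\mathbb R^d}\Big|\sum_{i,j}(P_{ij}-G_{ij})\,y_{ij}1(x_{ij}\le x)\Big|\lesssim(\log n)^{d+2}.$$

For example, suppose $n$ doses are assigned at random to $n$ units. Let $y_{ij}$ be the outcome of unit $i$ under dose $j$, and let $x_{ij}$ record the dose and the covariates of the unit. The corollary covers all outcome totals over dose ranges and rectangular subgroups at once. It requires no smoothness of the outcomes.

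**Theorem 6.2 (Empirical copulas).** Suppose Assumption 3.1 holds. The sample and $\mathbb G$ can be coupled so that, with high probability,
$$\sup_{u\in[0,1]^d}\big|n^{1/2}\{C_n(u)-C(u)\}-\mathbb G(u)\big|\lesssim n^{-1/2}(\log n)^{d+2}.$$

See Supplements B and C for the proofs.

**Remark 6.1 (Optimal exponent).** Fix $u$ with $\operatorname{var}\mathbb G(u)>0$. The count $nC_n(u)$ is an integer, whereas the fractional part of $nC(u)+n^{1/2}\mathbb G(u)$ is asymptotically uniform. Under every coupling, the error is therefore at least $n^{-1/2}/4$ with probability at least $1/2-o(1)$.

## A Velocity derivation

*Proof of Proposition 4.1.* Differentiating in $s$ gives
$$\frac d{ds}Ef(U_s)=-\frac1{2\alpha}E\langle W,\nabla f(U_s)\rangle+\frac12E\operatorname{tr}\{\Sigma\nabla^2f(U_s)\}. \tag{5}$$
By the first two identities in (1),
$$
\begin{aligned}
E\langle W,\nabla f(U_s)\rangle&=\tfrac12E\mathcal A\langle D,\nabla f(U_s+\alpha D)-\nabla f(U_s)\rangle\\
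&=\frac\alpha2\int_0^1E\mathcal A\{D^\top\nabla^2f(U_s+u\alpha D)D\}\,du.
\end{aligned}
$$
For fixed $x$ and $D$, the Lyapunov equation and Gaussian integration by parts give
$$ED^\top\nabla^2f(x+Z)D=2E\operatorname{tr}\{A_DS\nabla^2f(x+Z)\}=2E\langle A_DZ,\nabla f(x+Z)\rangle. \tag{6}$$

Condition on $\pi$ and take $x=\alpha W+u\alpha D$. After a shift of the Gaussian variable by $u\alpha D$, the right side of (6) becomes
$$2E\big\{\mathcal E(u\alpha h_D)\langle A_D(Z-u\alpha D),\nabla f(U_s)\rangle\mid\pi\big\}.$$
This handles the first term of (5).

For the second term, $\bar A=E\mathcal AA_D$ solves $S\bar A+\bar AS=2\Sigma$ by (1). The calculation in (6) shows that the term equals $\frac12E\langle\bar AZ,\nabla f(U_s)\rangle$. ∎

## B Combinatorial sum proof

### B.1 Lemmas

Fix $s\in(0,1)$ and a unit vector $\theta$. Put
$$\sigma=\|\Sigma\|_{op},\qquad\gamma=\frac\sigma{s\sigma+p},\qquad b_D=S^{1/2}A_D\theta,\qquad Q=\int_0^\infty e^{-tS}\theta\theta^\top e^{-tS}dt.$$
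Then $\Sigma\preceq\gamma S$, and $|h_D|^2\le1/p$ whenever $|D|\le1$.

**Lemma B.1 (Lyapunov bound).** If $|D|\le1$, then $|b_D|^2\le\frac12D^\top QD$. Moreover, $\operatorname{tr}(Q\Sigma)\le\gamma/2$ and $\operatorname{tr}Q\le1/(2p)$.

*Proof.* Work in an eigenbasis of $S$, with eigenvalues $\lambda_k$, and let $\psi(t)=\langle D,e^{-tS}\theta\rangle$. The $k$th coordinate of $b_D$ is
$$D_k\lambda_k^{1/2}\int_0^\infty e^{-t\lambda_k}\psi(t)\,dt.$$
By Cauchy–Schwarz, its square is at most $\frac12D_k^2\int\psi^2=\frac12D_k^2\,D^\top QD$. Sum over $k$.

Next, $\operatorname{tr}(QS)=\int_0^\infty\theta^\top Se^{-2tS}\theta\,dt=1/2$. The remaining claims follow from $\Sigma\preceq\gamma S$ and $pI\preceq S$. ∎

For $r\ge0$, define the random tensor $T_r=\mathcal A(b_D\otimes h_D^{\otimes r})$.

**Lemma B.2 (Mean).** For $r\ge1$, $|ET_r|\le\gamma p^{-(r-1)/2}$.

*Proof.* Let $H$ be a tensor of order $r+1$ with $|H|=1$. Write $H[h]$ for its contraction with $h$ in the second index. Then
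$$|\langle H,b_D\otimes h_D^{\otimes r}\rangle|\le p^{-(r-1)/2}\,|b_D|\,|H[h_D]|.$$
By (1) and Lemma B.1, $E\mathcal A|b_D|^2\le\operatorname{tr}(Q\Sigma)\le\gamma/2$. Also
$$E\mathcal A(h_Dh_D^\top)=2S^{-1/2}\Sigma S^{-1/2}\preceq2\gamma I,$$
so $E\mathcal A|H[h_D]|^2\le2\gamma$. Apply Cauchy–Schwarz to the positive functional $E\mathcal A$, and maximize over $H$. ∎

**Lemma B.3 (Fluctuation).** Let $\Phi$ take values in a Euclidean space. Suppose $|\Phi(D)|^2\le D^\top Q_0D$ for $|D|\le1$, where $Q_0\succeq0$. Then $T=\mathcal A\Phi(D)$ satisfies
$$\|T-ET\|_p\lesssim p\{\operatorname{tr}(Q_0\Sigma)+p\|Q_0\|_{op}\}^{1/2}.$$

*Proof.* Write $\pi^{kl}$ for $\pi$ with entries $k$ and $l$ exchanged, and let
$$\Gamma=n^{-1}\sum_{k<l}|T(\pi^{kl})-T(\pi)|^2.$$

1. *Reduction to $\Gamma$.* The spectral gap for random transpositions [DS81] states that every function $F$ satisfies
$$\operatorname{var}F\le\frac1{2n}E\sum_{k<l}\{F(\pi^{kl})-F(\pi)\}^2.$$
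Let $f=|T-ET|$. Applying the inequality to each coordinate of $T$ gives $\|f\|_2^2\le E\Gamma/2$. For $r\ge2$ and $x,x'\geq0$,
$$(x^{r/2}-x'^{\,r/2})^2\le\tfrac{r^2}4(x-x')^2(x^{r-2}+x'^{\,r-2}).$$
Taking $F=f^{r/2}$ and using exchangeability gives $Ef^r\le(Ef^{r/2})^2+\frac{r^2}4E(f^{r-2}\Gamma)$. By Hölder's inequality,
$$\|f\|_r^2\le\|f\|_{r/2}^2+\tfrac{r^2}4\|\Gamma\|_{r/2}.$$
Iterating over $r=p,p/2,\dots$ while $r\ge2$ yields $\|f\|_p^2\le p^2\|\Gamma\|_{p/2}$.

2. *Bound on $\Gamma$.* Let $q_{ij}=a_{ij}^\top Q_0a_{ij}\in[0,\|Q_0\|_{op}]$, with row sums $q_{i\cdot}$ and column sums $q_{\cdot j}$. Let $Y=\sum_iq_{i\pi_i}$, so that $EY=n^{-1}\sum_{i,j} q_{ij}\le\operatorname{tr}(Q_0\Sigma)$. For every permutation,
$$|\Phi(D_{ij})|^2\le4(q_{i\pi_i}+q_{j\pi_j}+q_{i\pi_j}+q_{j\pi_i}).$$
Passing from $\pi$ to $\pi^{kl}$ affects only the pairs that meet $\{k,l\}$, and there are fewer than $2n$ of them. Also $Y(\pi^{kl})\le Y+q_{k\pi_l}+q_{l\pi_k}$. Cauchy–Schwarz therefore gives
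$$|T(\pi^{kl})-T(\pi)|^2\lesssim\sum_{i,j\in\{k,l\}}q_{i\pi_j}+\frac{Y+q_{k\cdot}+q_{l\cdot}+q_{\cdot\pi_k}+q_{\cdot\pi_l}}n.$$
Summing over $k<l$ and dividing by $n$ shows that $\Gamma\lesssim Y+EY$.

3. *Moments of $Y$.* A uniform permutation conditioned on $\pi_i=j$ is obtained from an unconditioned one by at most one transposition. This raises $Y$ by at most $2\|Q_0\|_{op}$. Hence, for real $m\ge1$,
$$EY^m=\frac1n\sum_{i,j}q_{ij}E(Y^{m-1}\mid\pi_i=j)\le EY\,(\|Y\|_m+2\|Q_0\|_{op})^{m-1}.$$
If $\|Y\|_m\ge2m\|Q_0\|_{op}$, this implies $\|Y\|_m\le eEY$. Thus $\|Y\|_{p/2}\le eEY+p\|Q_0\|_{op}$.

The three steps together prove the lemma. ∎

### B.2 Main results

*Proof of Theorem 6.1.* Define the symmetric Hermite tensors $H_r(\xi)$ by $\mathcal E(h)=\sum_r\langle h^{\otimes r},H_r\rangle/r!$. For a fixed tensor $T$, orthogonality and Gaussian hypercontractivity [Jan97, Theorem 5.10] give
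$$\|\langle T,H_r\rangle\|_p\le p^{r/2}(r!)^{1/2}|T|. \tag{7}$$

Differentiating the generating function in direction $b$ gives
$$\langle b,\xi-h\rangle\mathcal E(h)=\sum_{r\ge0}\frac{\langle b\otimes h^{\otimes r},H_{r+1}\rangle}{r!}.$$
Since $\langle\theta,A_D(Z-u\alpha D)\rangle=\langle b_D,\xi-u\alpha h_D\rangle$, integration in $u$ yields
$$-2\langle\theta,V_s\rangle=\langle T_0-ET_0,H_1\rangle+\sum_{r\ge1}\frac{\alpha^r}{(r+1)!}\langle T_r,H_{r+1}\rangle.$$

By Lemma B.1, Lemma B.3 applies to $T_r$ with $Q_0=p^{-r}Q/2$. It gives
$$\|T_r-ET_r\|_p\lesssim p^{1-r/2}(1+\gamma)^{1/2}\qquad(r\ge0).$$
Apply (7) conditionally on $\pi$, and use Lemma B.2 for the means. We obtain
$$\|\langle\theta,V_s\rangle\|_p\lesssim\sum_{r\ge0}\frac{p\gamma+p^{3/2}(1+\gamma)^{1/2}}{\{(r+1)!\}^{1/2}}\lesssim p\gamma+p^{3/2}(1+\gamma)^{1/2}.$$

Since $\gamma\le\sigma/p$, summing over an orthonormal basis verifies the integrability required in Section 4.3. Finally, $\int_0^1\gamma\,ds=\log(1+\sigma/p)$, and $\gamma\le1/s$ gives $\int_0^1(1+\gamma)^{1/2}ds\le3$. Substitute into (2). The coupling does not depend on $\theta$. ∎

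*Proof of Corollary 6.1.* Replace each coordinate of the marks by its rank among the distinct values of that coordinate. The marks then lie in $\{1,\dots,n^2\}^d$, and there are at most $(n^2+1)^d$ relevant orthants.

Apply Theorem 6.1 to $v_{ij}=\ell^{-d/2}y_{ij}\phi(x_{ij})$ with $p=(\kappa+3d)L$. By (3), the error for each orthant has $L^p$ norm $O(L^{d+2})$. It exceeds $e$ times that norm with probability at most $e^{-p}$. A union bound completes the proof. ∎

## C Empirical copula proof

### C.1 Lemmas

**Lemma C.1 (Unranked counts).** There is a $C$-bridge $B$ such that, with high probability, every grid point $u$ satisfies
$$|\#\{i:X_i\le u\}-nC(u)-B(u)|\lesssim L^{d+2}.$$

*Proof.* Let $\lceil nX_i\rceil\in\{1,\dots,n\}^d$ be the cell containing $X_i$. Choose populations $z_1,\dots,z_N$ whose empirical laws converge to the law of this cell as $N\to\infty$. Apply Theorem 6.1 to permutations of $N$ objects, with
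$$v_{ij}=\ell^{-d/2}\phi(z_j)1(i\le n),\qquad p=(\kappa+3d)L.$$
The first inequality of (4) bounds the norm of the covariance by $nN/(N-1)\le2n$. The coupling bound is therefore $O(L^2)$, uniformly in $N$.

As $N\to\infty$, $W$ converges in law to the centered version of $\ell^{-d/2}\sum_i\phi(\lceil nX_i\rceil)$. Likewise $W^G$ converges to the Gaussian vector with the same covariance. Take a weak limit of the couplings along a subsequence. The moment bounds survive by lower semicontinuity.

Now use (3) and a union bound as in Corollary 6.1. The resulting Gaussian vector has the law of a $C$-bridge on the grid, and we extend it to the cube. ∎

**Lemma C.2 (Brownian motion on two clocks).** Suppose $0=s_0\le\dots\le s_n=n$ and
$$|s_b-s_a-(b-a)|\le\Lambda(b-a)^{1/2}\qquad(a<b).$$
There are jointly Gaussian vectors $(\eta_k)$ and $(\eta_k')$, distributed as Brownian motion at the times $(s_k)$ and $(k)$ respectively, such that $\max_k\|\eta_k-\eta_k'\|_2\lesssim\Lambda\log n$.

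*Proof.* We run Lévy's midpoint construction on both clocks with the same noise. Set $\eta_0=\eta_0'=0$ and $\eta_n=\eta_n'\sim N(0,n)$. Split each integer interval $[a,b]$ with $b-a\ge2$ at $m=\lfloor(a+b)/2\rfloor$. Put
$$\Delta=s_b-s_a,\quad\Delta'=b-a,\quad\lambda=\frac{s_m-s_a}\Delta,\quad\lambda'=\frac{m-a}{\Delta'},$$
with $\lambda=\lambda'$ if $\Delta=0$. With a fresh standard Gaussian $\zeta$, set
$$\eta_m=(1-\lambda)\eta_a+\lambda\eta_b+\varsigma\zeta,\qquad\varsigma=\{\lambda(1-\lambda)\Delta\}^{1/2}.$$
Define $\eta'_m$ by the primed formula with the same $\zeta$. Both vectors have the required laws.

We claim that $|\lambda-\lambda'|\le4\Lambda/\sqrt{\Delta'}$. If $\Delta\ge\Delta'/2$, this follows from $|s_m-s_a-\lambda'\Delta|\le2\Lambda\sqrt{\Delta'}$. Otherwise the hypothesis gives $2\Lambda/\sqrt{\Delta'}>1$, and the claim is trivial.

Consequently $|\varsigma^2-\varsigma'^2|\lesssim\Lambda\sqrt{\Delta'}$. Since $\varsigma'^2\ge2\Delta'/9$, we get $|\varsigma-\varsigma'|\lesssim\Lambda$. The errors $e_k=\eta_k-\eta'_k$ satisfy
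$$e_m=(1-\lambda)e_a+\lambda e_b+(\lambda-\lambda')(\eta_b'-\eta_a')+(\varsigma-\varsigma')\zeta.$$
Hence $\|e_m\|_2\le\max(\|e_a\|_2,\|e_b\|_2)+O(\Lambda)$. The recursion has $O(\log n)$ levels. ∎

### C.2 Time change

*Proof of Proposition 5.1.* Put $\varepsilon=L/n$ and $\omega=w+\varepsilon$. The function $\omega$ is concave and 1-Lipschitz, and $\int_0^1ds/\omega(s)\lesssim L$.

**1. Separating the margin.** Define
$$F_s(y)=\int_{z\le y}c_{j,s}(z)\,dz,\qquad g_{s,y}(z)=\{1(z\le y)-F_s(y)\}\,c_{j,s}(z)^{1/2}.$$
Then $\langle g_{s,y},g_{s,y'}\rangle=F_s(y\wedge y')-F_s(y)F_s(y')$. Comparing covariances, we may represent $B$ on the grid as
$$B(t,y)=\int_0^tF_s(y)\,d\beta(s)+n^{1/2}\int_0^t\langle g_{s,y},dM_s\rangle. \tag{8}$$
Here $\beta$ is $n^{1/2}$ times a standard Brownian bridge, and it agrees with $B_j$ on the grid. The process $M$ is a cylindrical Brownian motion on $L^2(dz)$, independent of $\beta$. Its coordinates in an orthonormal basis are independent standard Brownian motions.

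Let $\bar F$ and $\bar g$ be obtained by clipping $s$ to $[\varepsilon,1-\varepsilon]$. Total variation distance is at most the $L^2$ distance between root densities. Thus part 1 of Assumption 3.1 gives
$$|\bar F_s(y)-\bar F_t(y)|+\|\bar g_{s,y}-\bar g_{t,y}\|_{L^2}\lesssim\int_s^t\frac{dr}{\omega(r)}\qquad(s<t). \tag{9}$$

Set
$$\Psi(t,y)=\int_0^t\bar F_s(y)\{n\,ds+d\beta(s)\},\qquad\Theta(t,y)=n^{1/2}\int_0^t\langle\bar g_{s,y},dM_s\rangle.$$
At each grid point, $nC+B-\Psi-\Theta$ is Gaussian with mean $O(L)$ and variance $O(L)$. With high probability, therefore,
$$nC+B=\Psi+\Theta+O(L)\quad\text{on the grid}. \tag{10}$$

**2. Size of the time change.** Gaussian tails for grid increments and the reflection principle within cells show that, with high probability,
$$|\beta(t)-\beta(s)|\lesssim\{L(n|t-s|+1)\}^{1/2}\quad\text{for all }s,t. \tag{11}$$
We work on this event, which depends only on $\beta$. It implies $|\beta(t)|\lesssim\{nL\omega(t)\}^{1/2}$. It also bounds the overshoot in the definition of $\tau_k$:
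$$n\tau_k+\beta(\tau_k)=k+O(L^{1/2}). \tag{12}$$

Hence $\delta=|\tau_k-t_k|$ satisfies $\delta^2\lesssim\varepsilon\omega(\tau_k)\le\varepsilon\{\omega(t_k)+\delta\}$. Since $\varepsilon\le\omega$, it follows that $\delta^2\lesssim\varepsilon\omega(t_k)$ and $\omega(\tau_k)\asymp\omega(t_k)$.

For $k\ge1$, let $J_k$ be the smallest interval containing $t_{k-1},t_k,\tau_{k-1},\tau_k$. Concavity and the Lipschitz property of $\omega$ give
$$|J_k|\lesssim\{\varepsilon\omega(t_k)\}^{1/2},\qquad\omega\asymp\omega(t_k)\text{ on }J_k. \tag{13}$$
By (9), the variations of $\bar F$ and $\bar g$ over $J_k$ are $O(\{\varepsilon/\omega(t_k)\}^{1/2})$. The case $k=0$ of the proposition is trivial, since $\tau_0=0$.

**3. The marginal part.** Suppress $y$, and write $t=t_k$ and $\tau=\tau_k$. Integration by parts gives
$$\Psi(\tau)-\Psi(t)+\bar F_t\beta(t)=n\int_t^\tau(\bar F_s-\bar F_\tau)\,ds+\bar F_\tau\{n(\tau-t)+\beta(\tau)\}-\int_t^\tau\beta\,d\bar F.$$
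By (12) and (13), the three terms are $O(L)$, $O(L^{1/2})$, and $O(L)$.

The functions $\bar F_t(y)$ and $C_j(t,y)$ differ only within $\varepsilon$ of an endpoint, where $|\beta(t)|\lesssim L$. Therefore
$$\Psi(\tau_k,y)=\Psi(t_k,y)-C_j(t_k,y)\beta(t_k)+O(L). \tag{14}$$

**4. The new bridge.** Condition on $\beta$, and put $s_k=n\tau_k$. By (11) and (12),
$$|s_b-s_a-(b-a)|\lesssim\{L(s_b-s_a+1)\}^{1/2}.$$
Solving this inequality bounds its left side by a constant times $\{L(b-a)\}^{1/2}+L$. So Lemma C.2 applies with $\Lambda\lesssim L$.

Use its coupling independently for each coordinate of $n^{1/2}M$, and fill in between grid times with Brownian bridges. This gives a cylindrical Brownian motion $M'$ such that the variables $e_k=n^{1/2}(M_{\tau_k}-M'_{t_k})$ are conditionally jointly Gaussian, with
$$E(\langle f,e_k\rangle^2\mid\beta)^{1/2}\lesssim L^2\|f\|_{L^2}. \tag{15}$$
Off the event (11), take $M'=M$.

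The conditional law of $M'$ does not depend on $\beta$, so $M'$ is independent of $\beta$. Define $B'$ and $\Theta'$ by replacing $M$ with $M'$ in (8) and in $\Theta$. Then $B'$ has the law of a $C$-bridge on the grid, has the same $j$th margin as $B$, and satisfies (10) with $\Theta'$ in place of $\Theta$. Extend it to the cube.

**5. The residual part.** Given $\beta$, the difference
$$\Theta(\tau_m,y)-n^{1/2}\sum_{k\le m}\langle\bar g_{t_k,y},M_{\tau_k}-M_{\tau_{k-1}}\rangle$$
is centered Gaussian. By (9) and (13), its variance is at most a constant times $n\varepsilon\int_0^1ds/\omega\lesssim L^2$. The same holds for $\Theta'(t_m,y)$ and the increments $M'_{t_k}-M'_{t_{k-1}}$.

By summation by parts, the two approximating sums differ by
$$\langle\bar g_{t_m,y},e_m\rangle-\sum_{k<m}\langle\bar g_{t_{k+1},y}-\bar g_{t_k,y},e_k\rangle.$$
This variable is conditionally centered Gaussian, with standard deviation $O(L^3)$ by (9) and (15). A union bound over the grid gives, with high probability,
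$$\Theta(\tau_m,y)=\Theta'(t_m,y)+O(L^{7/2}).$$
Combine this with (14) and with (10) for both bridges. ∎

### C.3 Collecting results

*Proof of Theorem 6.2.* For $0\le j\le d$, let $N_j(u)$ count the observations with $R_{il}\le nu_l$ for $l\le j$ and $X_{il}\le u_l$ for $l>j$. We show by induction that some $C$-bridge $B$ satisfies, with high probability and uniformly on the grid,
$$N_j(u)=nC(u)+B(u)-\sum_{l\le j}C_l(u)B_l(u_l)+O(L^{d+2}). \tag{16}$$
Lemma C.1 is the case $j=0$. Suppose (16) holds for $j-1$ with the bridge $B$, and apply Proposition 5.1 in coordinate $j$.

**1. Replacing ranks by $\tau$.** Evaluate the induction hypothesis with all coordinates except $j$ equal to one. Together with (12), it gives
$$\#\{i:X_{ij}\le\tau_k\}=k+O(L^{d+2}).$$
The sets $\{i:X_{ij}\le\tau_k\}$ and $\{i:R_{ij}\le k\}$ are nested. Hence
$$N_j(t_k,y)=N_{j-1}(\tau_k,y)+O(L^{d+2}).$$

**2. Earlier correction terms.** Let $l<j$. If $u_l\in\{0,1\}$, then $B_l(u_l)=0$. Otherwise, part 2 of Assumption 3.1 gives
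$$|C_l(\tau_k,y)-C_l(t_k,y)|\lesssim w(u_l)^{-1/2}\int_{J_k}w^{-1/2}\lesssim\{\varepsilon/w(u_l)\}^{1/2}.$$
The last step uses (13) on $\{w\ge\varepsilon\}$ and direct integration on $\{w<\varepsilon\}$.

With high probability, $|B_l(u_l)|\lesssim\{nLw(u_l)\}^{1/2}$ on the grid. Replacing $\tau_k$ by $t_k$ therefore changes each correction term by $O(L)$. Moreover, Proposition 5.1 with $k=n$ gives $B_l=B'_l+O(L^{7/2})$ on the grid, and $0\le C_l\le1$.

Now evaluate the induction hypothesis at the grid point $(\tau_k,y)$ and apply Proposition 5.1 to its first two terms. This proves (16) for $j$, with the bridge $B'$. Since $N_d=nC_n$, the theorem holds on the grid.

**3. Points off the grid.** Let $B$ be the final bridge, and round $u$ down to a grid point $\bar u$. Then $C_n(u)=C_n(\bar u)$ and $n|C(u)-C(\bar u)|\le d$.

We have $E\{B(u)-B(u')\}^2\le n\|u-u'\|_1$. Dudley's entropy bound and Gaussian concentration show that, with high probability, $B$ oscillates by $O(L^{1/2})$ on every cell.

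It remains to bound $|C_l(u)-C_l(\bar u)|\,|B_l(\bar u_l)|$. If $\bar u_l\notin[1/n,1-2/n]$, the second factor is $O(L^{1/2})$. Otherwise, the two parts of Assumption 3.1 bound the first factor by a constant times
$$\{nw(\bar u_l)\}^{-1}+\{nw(\bar u_l)\}^{-1/2}.$$
The second factor is $O(\{nLw(\bar u_l)\}^{1/2})$, so the product is again $O(L^{1/2})$.

Thus (16) with $j=d$ holds on the whole cube. Divide by $n^{1/2}$. ∎

## D Examples

If the density $c$ is positive and Lipschitz on $[0,1]^d$, then $c^{1/2}$ is Lipschitz and $c$ is bounded. Both parts of Assumption 3.1 follow.

For a nonsingular Gaussian copula, let $x$ and $x'$ be the standard normal quantiles of $s$ and $t$. The Gaussian tail bound gives $w(s)\le e^{-x^2/2}/2$, so $dx/ds\lesssim1/w(s)$. On the normal scale, the conditional law is Gaussian with a fixed nonsingular covariance and a mean linear in $x$. Its root density is therefore Lipschitz in $x$ in $L^2$. Hellinger distance is invariant under the change of scale, which proves part 1.

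A bivariate margin with correlation $\rho$ has copula density
$$\frac1{\sqrt{1-\rho^2}}\exp\Big\{\frac{2\rho xx'-\rho^2(x^2+x'^2)}{2(1-\rho^2)}\Big\}\le\frac{e^{(x^2+x'^2)/4}}{\sqrt{1-\rho^2}}\le\frac{\{w(s)w(t)\}^{-1/2}}{2\sqrt{1-\rho^2}}.$$
This proves part 2.
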